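\documentclass{amsart}
\usepackage{amssymb,array}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}
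\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Indefinite classical groups made discrete]{Indefinite classical
groups made discrete and the stable range of their homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homology of $\Or(p,q)$, $\Un(p,q)$ and $\Sp(p,q)$,
regarded as discrete groups, and identify the obstructions to
homological stability in all degrees below $p+q$. In particular, after
inverting $2$ the homology of $\Or(n,n)$ is stable in degrees below
$2n$. This doubles the known range, and the factor $2$ is best
possible. We also prove Milnor's isomorphism conjecture for $\Or(p,q)$
and $\Un(p,q)$ in degrees below $p+q$.

The main step shows that, in this range, stabilising by a positive line
and stabilising by a negative line are independent of one another. It
rests on the complex of non-degenerate flags of all signatures.
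\end{abstract}

\maketitle

\section{Introduction and discussion of results}

\subsection{General introduction}
The homology of a classical group over an infinite field can rarely be
computed. In low degrees, however, it does not change when the
underlying space is enlarged, and it is then governed by hermitian
$K$-theory. The stability problem asks how far these low degrees
extend. Sah \cite{Sah} showed that the homology of the compact group
$\Or(n)$, made discrete, is stable in degrees below $n$, and
Cathelineau \cite{Cat} obtained a similar range over algebraically
closed fields. For indefinite forms there are stability theorems by
Vogtmann \cite{Vog}, Mirzaii \cite{Mir}, Essert \cite{Ess} and Sprehn
and Wahl \cite{SW}, among others. They are based on totally isotropic
subspaces, and the best of the ranges grow like the Witt index. For
$\Or(n,n)$ this is only half the dimension. Schlichting \cite{Sch}
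gained the missing factor $2$ for symplectic groups. For the real
groups $\Or(n,n)$ the Stiefel--Whitney classes rule out such a gain
with integer coefficients. To our knowledge it has been open whether
the gain is possible away from the prime $2$.

Stability is also the main source of information on Milnor's
isomorphism conjecture \cite{Mil}, often named after Friedlander and
Milnor. It predicts that a Lie group made discrete has the same
homology with finite coefficients as the classifying space of the Lie
group. Suslin \cite{Sus} proved the stable version for general linear
groups, and Karoubi \cite{Kar} deduced it for the groups of hyperbolic
forms. The stability theorems above then yield the conjecture for
$\Or(p,q)$ and $\Un(p,q)$ in degrees up to about $\min(p,q)$. For
$\mathrm{GL}_n(\C)$, Galatius, Kupers and Randal-Williams \cite{GKRW2}
reach the degrees below $5n/3-1$.\footnote{A proof of the full
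conjecture was announced in the preprint \cite{Amr}. Later literature,
such as \cite{GKRW2}, treats the conjecture as open.}

In this paper we determine the optimal slope of stability for
$\Or(n,n)$ away from $2$, and we prove Milnor's conjecture for
$\Or(p,q)$ and $\Un(p,q)$ in a range which depends on the dimension
alone. Instead of isotropic flags we use \emph{non-degenerate} ones.
The isometry group is not transitive on those of a given type, and it
is essential to keep all signatures in play at once.

\subsection{Detailed statement of results}
\subsubsection{Theorem \ref{thmA}}
Let $\D$ be one of $\R$, $\C$, $\mathbb{H}$, with its standard
involution, and put $\kappa:=\dim_\R\D$. A \emph{space} is a
finite-dimensional right $\D$-vector space $V$ with a non-degenerate
hermitian form $h$. We write $G(V)$ for its isometry group, regarded as
a \emph{discrete} group. Let $V_{p,q}$ be the space with orthogonal
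basis $a_1,\dots,a_p,b_1,\dots,b_q$, where $h(a_i,a_i)=1$ and
$h(b_j,b_j)=-1$, and put $G_{p,q}:=G(V_{p,q})$. An index $\infty$
indicates the union over all finite values. The three cases, together
with a coefficient ring $R$ and a number $c$, are as follows.

\begin{center}
\begin{tabular}{|c|c|c|c!{\vrule width 1pt}c|c|}\hline
geometric type & $\D$ & $\kappa$ & $G_{p,q}$ & $R$ & $c$\\ \hline
orthogonal & $\R$ & $1$ & $\Or(p,q)$ & $\Z[1/2]$ & $2$\\
unitary & $\C$ & $2$ & $\Un(p,q)$ & $\Z$ & $2$\\
quaternionic & $\mathbb{H}$ & $4$ & $\Sp(p,q)$ & $\Z$ & $4$\\ \hline
\end{tabular}
\end{center}

\begin{thmx}\label{thmA}
Let $p\ge1$ and $q\ge0$. Then
\[
H_d(G_{p,q},G_{p-1,q};R)=0\qquad\text{for } d<\min(cp,\,p+q).
\]
In particular, the map
\[
H_d(\Or(n,n);\Z[1/2])\longrightarrow H_d(\Or(n+1,n+1);\Z[1/2])
\]
is bijective for $d<2n$ and surjective for $d=2n$.
\end{thmx}

Replacing $h$ by $-h$ exchanges the roles of $p$ and $q$, here and
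throughout. In the Appendix we show that, for odd $n$, the relative
homology of the last map is non-zero in degree $2n+1$ or $2n+2$.

\subsubsection{Theorem \ref{thmB}}
We deduce Theorem \ref{thmA} from a description of the integral
obstruction groups. In the orthogonal case let $w(g)$ be the sign of
the determinant of the upper left $p\times p$ block of $g\in G_{p,q}$.
This is the character which equals $\det$ on $\Or(p)$ and is trivial on
$\Or(q)$ and on the identity component. In the other cases put $w:=1$.
We write $M^w$ for the twist of a module $M$ by $w$.

\begin{thmx}\label{thmB}
Let $p\ge1$ and $q\ge0$. There is a homomorphism
\[
H_d(G_{p,q},G_{p-1,q};\Z)\longrightarrow
H_{d-\kappa p}(G_{p,\infty};\Z^w)
\]
which is bijective for $d<p+q$ and surjective for $d=p+q$.
\end{thmx}

Thus the only obstructions below the dimension are those which a bundle
of $(\kappa p-1)$-spheres produces in its Gysin sequence.

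The proof has two parts. The first, Theorem \ref{thm:finite}, says that
the left hand side does not depend on $q$ as long as $d<p+q$. The
second, Theorem \ref{thm:infinite}, treats $q=\infty$.

\begin{remark}[Origin of the methods]
The principle that stability is controlled by a complex of
decompositions, and by the coinvariants of its top homology, is due to
Galatius, Kupers and Randal-Williams \cite{GKRW1,GKRW2}. We use it in
an elementary form with two stabilisation maps. The sphericity of the
complex of non-degenerate subspaces is a theorem of Devillers, Gramlich
and M\"uhlherr \cite{DGM}; we include a short proof for our situation.
Cancelling congruent pieces around a circumcentre is classical in the
theory of scissors congruence, and Sah applied it to stability for
definite forms; see \cite{Dup,Sah}. Subdivision was used by B\"okstedt,
Brun and Dupont \cite{BBD} to compare $\Or(n)$ with the Lorentz group.
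The stable form of their theorem is the case $\D=\R$, $p=1$ of Theorem
\ref{thm:infinite}.
\end{remark}

\subsubsection{Theorem \ref{thmC}}
We write $G^{\tp}$ for a Lie group with its usual topology and $G$ for
the underlying discrete group.

\begin{thmx}\label{thmC}
Let $A$ be a finite abelian group. The natural map
\[
H_d(G;A)\longrightarrow H_d(BG^{\tp};A)
\]
is an isomorphism for all $d<p+q$ in each of the following cases:
\begin{enumerate}
\item[(i)] $G=\Or(p,q)$ or $G=\Un(p,q)$;
\item[(ii)] $G^{\tp}$ has Lie algebra $\mathfrak{su}(p,q)$;
\item[(iii)] $G^{\tp}$ has Lie algebra $\mathfrak{so}(p,q)$ and $A$ is
a $2$-group.
\end{enumerate}
\end{thmx}

We make no claim in degrees $d\ge p+q$, nor for the identity component
of $\Or(p,q)$ at odd primes.

\subsection{Organisation and notation}
Section \ref{sec:flags} concerns the complex of non-degenerate flags.
The two parts of the proof of Theorem \ref{thmB} occupy Sections
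\ref{sec:finite} and \ref{sec:infinite}, and Theorem \ref{thmA} is
deduced in the latter. Theorem \ref{thmC} is proved in Section
\ref{sec:top}. The Appendix shows that our bounds cannot be
substantially improved.

\medskip
\begin{tabular}{l|l}
$\langle v_1,\dots,v_k\rangle$ & the $\D$-span of the vectors $v_i$\\
$W^\perp$ & the orthogonal complement of $W$\\
$H_*(G;\mathcal{C})$ & the hyperhomology of a complex $\mathcal{C}$ of
$G$-modules\\
$M_G$ & the coinvariants of a $G$-module $M$\\
$\mathcal{C}[1]$ & the complex $\mathcal{C}$, shifted up by one degree\\
$I$, $J$ & the identity matrix and the matrix with all entries $1$.
\end{tabular}
\medskip

A vector $v$, or the line it spans, is called \emph{positive} or
\emph{negative} according to the sign of $h(v,v)$. For a non-degenerate
subspace $W\subseteq V$ we regard $G(W)$ as the pointwise stabiliser of
$W^\perp$. Witt's extension theorem and Shapiro's lemma are used
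freely. So is the fact that conjugation by an element $g\in G$,
combined with the action of $g$ on the coefficients, induces the
identity on the homology of $G$.

\section{Cycles from non-degenerate flags}\label{sec:flags}

In this section $V$ is a space of dimension $n$. Our aim is Theorem
\ref{thm:flags}, which provides the input for Section \ref{sec:finite}.

\begin{definition}[Flag complex]
The chain complex $\cB(V)$ has as basis in degree $k$ the flags
$0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_k=V$ of non-degenerate
subspaces. Its differential is $\sum_{0<i<k}(-1)^id_i$, where $d_i$
omits $W_i$. We put $\St(V):=H_n(\cB(V))$.
\end{definition}

Thus $\St(V)$ consists of the integral combinations
$z=\sum_F z(F)F$ of complete non-degenerate flags with $d_iz=0$ for
$0<i<n$. In particular, $\St(0)=\Z$. For a basis $v_1,\dots,v_n$ of $V$
we set
\[
[v_1,\dots,v_n]:=\sum_{\pi}\sgn(\pi)\,
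\bigl(\langle v_{\pi(1)}\rangle\subset
\langle v_{\pi(1)},v_{\pi(2)}\rangle\subset\dots\subset V\bigr),
\]
where $\pi$ runs over the permutations of $\{1,\dots,n\}$. This lies in
$\St(V)$ if every subset of the basis spans a non-degenerate subspace.

\begin{theorem}\label{thm:flags}
\textup{(i)} We have $H_k(\cB(V))=0$ for $k\ne n$.

\textup{(ii)} The group $\St(V)_{G(V)}$ is generated by the elements
$[v_1,\dots,v_n]$ for orthogonal bases containing at most one positive
and at most one negative vector. In particular, it vanishes for
$n\ge3$.
\end{theorem}

The proof requires three lemmas.

\begin{lemma}\label{lem:generic}
Let $\cW$ be a finite set of non-zero non-degenerate subspaces of $V$.
For each $k$ let $N_k$ be a nowhere dense set of hermitian $k\times k$
matrices. Then $\prod_{W\in\cW}W$ contains a dense set of families
$(v_W)$ such that, for every chain $W_1\subsetneq\dots\subsetneq W_k$
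in $\cW$, the Gram matrix of $v_{W_1},\dots,v_{W_k}$ lies outside
$N_k$.
\end{lemma}

\begin{proof}
Fix a chain. The Gram matrix is a real polynomial map on $\prod_iW_i$.
Choose non-isotropic vectors $v_i\in W_i\cap W_{i-1}^\perp$, where
$W_0:=0$. For $i\le j$, moving $v_j$ in the direction
$\langle v_i\rangle$ changes, to first order, only the entries $(i,j)$
and $(j,i)$, and it changes them arbitrarily subject to being
hermitian. So the map is a submersion at this point, and hence outside
a proper algebraic subset. It follows that the preimage of $N_k$ is
nowhere dense. There are only finitely many chains.
\end{proof}

\begin{lemma}\label{lem:subdiv}
Let $z\in\St(V)$. For every non-zero member $W$ of a flag occurring in
$z$ choose $v_W\in W$. Suppose that $v_{W_1},\dots,v_{W_n}$ is a basis
for each flag $F=(W_i)$ occurring in $z$. Then
\[
z=\sum_F z(F)\,[v_{W_1},\dots,v_{W_n}].
\]
\end{lemma}

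\begin{proof}
Let $F_\pi$ be the flag indexed by $\pi$ in
$[v_{W_1},\dots,v_{W_n}]$. Then $F_{\mathrm{id}}=F$. For
$\pi\ne\mathrm{id}$ let $j$ be the largest index moved by $\pi$, and
put $i:=\pi(j)<j$. The members of $F_\pi$ of dimension less than $j$ do
not involve $v_{W_i}$, and the remaining ones are $W_j,\dots,W_n$. So
$F_\pi$ depends only on $d_iF$. As $d_iz=0$, we get
$\sum_Fz(F)F_\pi=0$.
\end{proof}

Let $\St^+(V)\subseteq\St(V)$ consist of the cycles all of whose flags
begin with a positive line, and put $\St^+(0):=\Z$.

\begin{lemma}\label{lem:centre}
For $n\ge2$ the image of $\St^+(V)$ in $\St(V)_{G(V)}$ is zero.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a hermitian $n\times n$ matrix with diagonal entries
$1$, and write $\Gamma_S$ for its principal submatrices. Call $\Gamma$
\emph{generic} if all $\Gamma_S$ are invertible and the real numbers
\[
t_S:=\text{sum of the entries of }\Gamma_S^{-1},\qquad
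t_\varnothing:=0,
\]
satisfy $t_S\ne t_T$ whenever $S\subsetneq T$. The identity matrix is
generic. Hence the non-generic matrices lie in a proper real algebraic
subset.

Let $z\in\St^+(V)$. Each non-zero member of a flag occurring in $z$
contains a non-empty open set of positive vectors. Moreover, rescaling
a hermitian matrix with positive diagonal to one with diagonal $1$ is a
continuous open map. By Lemmas \ref{lem:generic} and \ref{lem:subdiv},
$z$ is therefore a combination of elements $[v_1,\dots,v_n]$ such that
$h(v_i,v_i)=1$ and the Gram matrix is generic. We consider one of
these.

For $S\ne\varnothing$ let $c_S\in\langle v_i\mid i\in S\rangle$ be the
vector with $h(v_i,c_S)=1$ for all $i\in S$. If $S\subseteq T$, then
$c_T-c_S$ is orthogonal to all $v_i$ with $i\in S$, and so
\begin{equation}\label{eq:gram}
h(c_S,c_T)=h(c_S,c_S)=t_S.
\end{equation}
Along any chain of subsets, the first of the vectors $c_S$ and their
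successive differences are pairwise orthogonal. They are non-isotropic,
by genericity. So these vectors $c_S$ are independent and span a
non-degenerate subspace. Lemma \ref{lem:subdiv} gives
\[
[v_1,\dots,v_n]=\sum_\pi\sgn(\pi)\,
[c_{\{\pi(1)\}},c_{\{\pi(1),\pi(2)\}},\dots,c_{\{1,\dots,n\}}],
\]
with every term in $\St(V)$. Exchanging $\pi(1)$ and $\pi(2)$ reverses
the sign. It does not alter the Gram matrix of the basis, by
\eqref{eq:gram} and because $t_{\{i\}}=1$ for all $i$. Two bases with
the same Gram matrix differ by an isometry. So the terms cancel in
pairs in $\St(V)_{G(V)}$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:flags} (i)}]
We may assume that $n\ge2$. Up to sign and a shift by two degrees,
$\cB(V)$ is the augmented chain complex of the non-empty poset $\Delta$
of non-zero proper non-degenerate subspaces. Let $K$ be a finite
subcomplex of its order complex, of dimension at most $n-3$. It
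suffices to show that the inclusion of $K$ is null-homotopic.

Apply Lemma \ref{lem:generic} to the vertices of $K$ together with $V$,
taking for $N_k$ the singular matrices. For a simplex $\sigma$ of $K$
put $f(\sigma):=\langle v_W\mid W\in\sigma\rangle$, a subspace of
dimension at most $n-2$. Then
\[
\max\sigma\ \supseteq\ f(\sigma)\ \subseteq\
f(\sigma)+\langle v_V\rangle\ \supseteq\ \langle v_V\rangle
\]
are four order-preserving maps from the face poset of $K$ to $\Delta$.
Comparable maps are homotopic. The first map is homotopic to the
inclusion, and the last is constant.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:flags} (ii)}]
We identify a complete non-degenerate flag with the ordered orthogonal
decomposition of $V$ into the lines $W_i\cap W_{i-1}^\perp$. For a
non-degenerate subspace $N$, the signed sum over all shuffles of two
sequences of lines defines a $G(N)\times G(N^\perp)$-equivariant map
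\[
\mu_N\colon\St(N)\otimes\St(N^\perp)\longrightarrow\St(V).
\]
Indeed, $d_i$ merges two adjacent lines. The terms in which these come
from different factors cancel in pairs, and the others sum to zero
because both factors are cycles. We claim that
\begin{equation}\label{eq:decomp}
\St(V)=\sum_{N\text{ negative definite}}
\mu_N\bigl(\St(N)\otimes\St^+(N^\perp)\bigr),
\end{equation}
where $N=0$ is allowed.

Define the \emph{depth} of a flag as the number of negative lines with
which it begins. Let $z\in\St(V)$ and let $k$ be the largest depth
occurring in $z$. If $k=0$, then $z\in\St^+(V)$. Otherwise let $N$ be
negative definite of dimension $k$. The part $z_N$ of $z$ formed by the
flags with $W_k=N$ can be read as an element of
$\cB_k(N)\otimes\cB_{n-k}(N^\perp)$. The equations $d_iz=0$ for
$i\ne k$ and the maximality of $k$ show that
$z_N\in\St(N)\otimes\St^+(N^\perp)$. The trivial shuffle in
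$\mu_N(z_N)$ reproduces this part of $z$. Every other shuffle has a
positive line among the first $k$ places. Hence
$z-\sum_N\mu_N(z_N)$ involves only depths below $k$, and
\eqref{eq:decomp} follows by induction.

By Lemma \ref{lem:centre}, a summand of \eqref{eq:decomp} vanishes in
$\St(V)_{G(V)}$ if $\dim N^\perp\ge2$. By the same lemma, applied to
$(N,-h)$, it vanishes if $\dim N\ge2$. The remaining summands give the
stated generators.
\end{proof}

\section{The case of finite signature}\label{sec:finite}

In this section we show that the two stabilisation maps are independent
in degrees below the dimension.

\begin{theorem}\label{thm:finite}
Let $p\ge1$, $q\ge0$, and let $A$ be an abelian group. The map
\[
H_d(G_{p,q},G_{p-1,q};A)\longrightarrow H_d(G_{p,q+1},G_{p-1,q+1};A)
\]
is bijective for $d<p+q$ and surjective for $d=p+q$.
\end{theorem}

We begin by translating this into a statement about a single group.

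\begin{definition}[Frame complexes]
Let $\epsilon=(\epsilon_1,\dots,\epsilon_r)$ be a sequence of signs. An
\emph{$\epsilon$-frame} in a space $V$ is a family $(v_i)_{i\in S}$ of
pairwise orthogonal vectors, where $S\subseteq\{1,\dots,r\}$ and
$h(v_i,v_i)=\epsilon_i$. The chain complex $\cK^\epsilon(V)$ has the
$\epsilon$-frames as basis. The degree of a frame is $|S|$, so that the
empty frame has degree $0$. The differential is the alternating sum of
the omissions of one vector.
\end{definition}

Permuting $\epsilon$ gives an isomorphic complex. If $\epsilon'$ arises
from $\epsilon$ by deleting the entry $\epsilon_j$, then
$\cK^\epsilon(V)$ is the mapping cone of the sum of inclusions
\begin{equation}\label{eq:cone}
\iota\colon\bigoplus_{h(v,v)=\epsilon_j}\cK^{\epsilon'}(v^\perp)
\longrightarrow\cK^{\epsilon'}(V).
\end{equation}

\begin{proposition}\label{prop:frames}
For every space $V$ and all $d<\dim V$ we have
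\[
H_d(G(V);\cK^{+-}(V))=0.
\]
\end{proposition}

Theorem \ref{thm:finite} follows at once. Indeed,
$H_*(G_{p,q};\cK^+(V_{p,q}))$ is the relative homology of the pair
$(G_{p,q},G_{p-1,q})$. By \eqref{eq:cone}, the groups
$H_*(G_{p,q+1};\cK^{+-}(V_{p,q+1}))$ form the third term in the long
exact sequence of the map in the theorem, for $A=\Z$. They vanish in
degrees up to $p+q$, and by universal coefficients this persists for
any $A$.

For the proof of the proposition we need to know that repeating a sign
loses no homology.

\begin{lemma}\label{lem:repeat}
Suppose that the deleted sign $\epsilon_j$ also occurs in $\epsilon'$.
Then the inclusion $\cK^{\epsilon'}(V)\to\cK^\epsilon(V)$ is injective
on $H_*(G(V);-)$.
\end{lemma}

\begin{proof}
Put $G:=G(V)$. We have to show that the map $\iota$ in \eqref{eq:cone}
induces zero. We may assume that $\epsilon'=(\epsilon_j,\epsilon'')$,
and we write $\cL:=\cK^{\epsilon''}$. Then $\cK^{\epsilon'}(V)$ is
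spanned by the elements $z\in\cL(V)$ and $u\cdot z$, where
$h(u,u)=\epsilon_j$ and $z\in\cL(u^\perp)$. We have
$\partial(u\cdot z)=z-u\cdot\partial z$.

On the summand of \eqref{eq:cone} indexed by $v$ define a homotopy by
$T(z):=v\cdot z$ and $T(u\cdot z):=0$. It is $G$-equivariant, and
$\iota-\partial T-T\partial$ sends $z$ to $0$ and $u\cdot z$ to
$u\cdot z-v\cdot z$. Hence, up to homotopy, $\iota$ factors through
\[
\psi\colon\cN:=\bigoplus_{(u,v)}\cL(\langle u,v\rangle^\perp)[1]
\longrightarrow\cK^{\epsilon'}(V),\qquad
(u,v,z)\mapsto u\cdot z-v\cdot z,
\]
where $(u,v)$ runs over the orthogonal pairs with
$h(u,u)=h(v,v)=\epsilon_j$. Define equivariant chain maps by
\[
\tau(u,v,z):=(v,u,z),\qquad
\psi'(u,v,z):=u\cdot z-\tfrac{u+v}{\sqrt2}\cdot z.
\]
Then $\psi=\psi'-\psi'\tau$. If $\cN\ne0$, then it is induced from a
single summand $(u,v)$. On this summand $\tau$ agrees with the isometry
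which exchanges $u$ and $v$ and fixes $\langle u,v\rangle^\perp$
pointwise. That isometry centralises the stabiliser of $(u,v)$. So
$\tau$ induces the identity on $H_*(G;\cN)$, and $\psi$ induces zero.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop:frames}}]
We argue by induction on $n:=\dim V$, the case $n=0$ being empty. Put
$G:=G(V)$. By two applications of Lemma \ref{lem:repeat} it suffices to
prove that
\begin{equation}\label{eq:four}
H_d(G;\cK^{+-+-}(V))=0\qquad\text{for }d<n.
\end{equation}

Let $\cD$ be the chain complex with basis $(s;U_0,\dots,U_{k-1})$,
$k\ge0$, where $s$ is a $(+,-)$-frame and
$U_0\subsetneq\dots\subsetneq U_{k-1}\subsetneq V$ are non-degenerate
subspaces containing $s$. The zero subspace is allowed. The degree is
$|s|+k$, and the differential is
\[
(\partial s;U_0,\dots,U_{k-1})+(-1)^{|s|}\sum_{i}(-1)^i
(s;U_0,\dots,\widehat{U_i},\dots,U_{k-1}).
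\]
Filter $\cD$ by $|s|$. For fixed $s$ we obtain the augmented chain
complex of a poset with least element $\langle s\rangle$, unless $s$
spans $V$, in which case the poset is empty. Hence the homology of
$\cD$ is concentrated in degree $n$, and
\begin{equation}\label{eq:D}
H_d(G;\cD)=0\qquad\text{for }d<n.
\end{equation}

A $(+,-,+,-)$-frame is a pair $(s,s')$ of mutually orthogonal
$(+,-)$-frames. We define an equivariant chain map
$\phi\colon\cK^{+-+-}(V)\to\cD$ by
\begin{gather*}
\phi(s,\varnothing):=(s;\ ),\qquad \phi(s,(v)):=(s;v^\perp),\\
\phi(s,(a,b)):=(s;\langle a,b\rangle^\perp,b^\perp)
-(s;\langle a,b\rangle^\perp,a^\perp).
\end{gather*}
Now filter the source by $|s'|$ and the target by the codimension of
$U_0$, where $U_0:=V$ if $k=0$. The map $\phi$ respects these
filtrations. Its $j$th graded piece is
\[
\bigoplus_{W}\cK^{+-}(W^\perp)\otimes\Lambda(W)
\xrightarrow{\ 1\otimes\lambda_W\ }
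\bigoplus_{W}\cK^{+-}(W^\perp)\otimes\cB(W).
\]
Here $W$ runs over the non-degenerate subspaces of dimension $j$, and a
chain with $U_0=W^\perp$ is identified with the flag $(U_i\cap W)$. The
group $\Lambda(W)$ sits in degree $j$ and is free on the $(+,-)$-frames
which span $W$. The map $\lambda_W$ sends such a frame
$(v_1,\dots,v_j)$ to $[v_1,\dots,v_j]$.

Let $\cE(W)$ be the cone of $\lambda_W$. For $j=0$ it is acyclic. By
Theorem \ref{thm:flags} (i), the group $H_d(G(W);\cE(W))$ vanishes for
$d<j$, and for $d=j$ it is the cokernel of
$\Lambda(W)\to\St(W)_{G(W)}$. This is zero by Theorem
\ref{thm:flags} (ii). For $j\ge1$ the induction hypothesis applies to
$W^\perp$. All complexes in question consist of free abelian groups, so
the K\"unneth theorem gives
\[
H_d\bigl(G(W^\perp)\times G(W);\,\cK^{+-}(W^\perp)\otimes\cE(W)\bigr)=0
\qquad\text{for }d<(n-j)+(j+1).
\]
The group $G(W^\perp)\times G(W)$ is the stabiliser of $W$. Summing over
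the possible signatures of $W$, we see that the cone of $\phi$ has no
hyperhomology in degrees up to $n$. So $\phi$ is injective on
$H_d(G;-)$ for $d<n$, and \eqref{eq:four} follows from \eqref{eq:D}.
\end{proof}

\section{The case of infinite negative index}\label{sec:infinite}

In this section we complete the proofs of Theorems \ref{thmA} and
\ref{thmB}. We fix $p\ge1$ and put
\[
V:=V_{p,\infty},\qquad G:=G_{p,\infty},\qquad
\Omega:=\{v\in V\mid 0<h(v,v)<1\}.
\]
The set $\Omega_m:=\Omega\cap V_{p,m}$ is open in $V_{p,m}$ and
homeomorphic to $S^{\kappa p-1}\times\D^m\times(0,1)$. Let $C(\Omega)$
be the union of the singular chain complexes of the $\Omega_m$. Its
reduced homology is $\Z^w$, in degree $\kappa p-1$. The vector
$u:=a_p/\sqrt2\in\Omega$ has stabiliser $G_{p-1,\infty}$. Throughout,
$M$ denotes one of the modules $A$, $A^w$, where $A$ is an abelian
group with trivial action.

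\begin{theorem}\label{thm:infinite}
The inclusion of the orbit of $u$ induces an isomorphism
\[
H_*(G_{p-1,\infty};M)\longrightarrow H_*(G;C(\Omega)\otimes M).
\]
Consequently,
\begin{equation}\label{eq:thom}
H_d(G_{p,\infty},G_{p-1,\infty};M)\cong
H_{d-\kappa p}(G_{p,\infty};M^w)\qquad\text{for all }d.
\end{equation}
\end{theorem}

We first draw the consequences. Theorem \ref{thmB} is obtained by
letting $q$ tend to infinity in Theorem \ref{thm:finite} and applying
\eqref{eq:thom}. The unitary and quaternionic cases of Theorem
\ref{thmA} are then immediate.

In the orthogonal case we need to see that $H_j(G_{p,\infty};\Z^w)$ is
annihilated by $2$ for $j<p$. By \eqref{eq:thom}, with $p+1$ in place
of $p$, this group injects into $H_j(G_{p+1,\infty};\Z^w)$. The
reflection in $a_{p+1}$ centralises $G_{p,\infty}$ and acts on $\Z^w$
by $-1$. So the image is annihilated by $2$, as required. The last
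assertion of Theorem \ref{thmA} follows by passing through
$\Or(n+1,n)$: the relative groups of the two steps vanish in degrees
below $2n+1$ and $2n+2$, respectively.

It remains to prove Theorem \ref{thm:infinite}. We replace $C(\Omega)$
by a complex whose simplices span subspaces with just one positive
direction.

\begin{definition}[Lorentzian simplices]
For a finite family $\sigma=(v_i)$ in $\Omega$ put
$Q(\sigma):=(1-h(v_i,v_j))_{i,j}$. Let $Z$ be the simplicial complex of
the non-empty finite subsets of $\Omega$ whose real convex hull lies in
$\Omega$. Let $Y\subseteq Y'\subseteq Z$ be the subcomplexes on which
$Q$ is positive definite and positive semi-definite, respectively.
\end{definition}

The matrix $Q(\sigma)$ is the Gram matrix of the vectors
$\hat v_i:=(v_i,1)$ in the orthogonal sum of $(V,-h)$ and a positive
line. Conversely, let $Q$ be any positive definite matrix of size $k+1$
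with diagonal entries less than $1$. Then $J-Q$ has positive diagonal
and is negative definite on the hyperplane $\sum x_i=0$. So it has
signature $(1,k)$ and is the Gram matrix of $k+1$ independent vectors
in $V$. Their convex hull lies in $\Omega$, because
$0<x^*Qx\le\max_iQ_{ii}<1$ on the standard simplex. Thus these matrices
$Q$ are exactly those of the simplices of $Y$, and each $k$-simplex of
$Y$ spans a non-degenerate subspace of signature $(1,k)$.

We write $C(Y)$, $C(Y')$, $C(Z)$ for the ordered chain complexes. Their
bases are the tuples of vertices, repetitions allowed, which lie in a
simplex. Regarding tuples as affine simplices, we view them as
subcomplexes of $C(\Omega)$.

\begin{lemma}\label{lem:lorentz}
The inclusion $C(Y)\to C(\Omega)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The homology of an open subset of a finite-dimensional real vector
space is computed by its affine simplices. So $C(Z)\to C(\Omega)$ is a
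quasi-isomorphism, and we have to show that $H_*(Y',Y)$ and $H_*(Z,Y')$
vanish.

Let $K\subseteq Z$ be a finite subcomplex with vertices in $V_{p,m}$.
Choose $\eta>0$ such that $h(x,x)>\eta$ on the union of the convex
hulls of its simplices, a compact subset of $\Omega_m$. For the
vertices $v$ of $K$ choose pairwise orthogonal vectors
$e_v\in V_{p,m}^\perp$ with $h(e_v,e_v)=-\eta$, and put $f(v):=v+e_v$.
Let $\sigma$ be a simplex of $K$. By the choice of $\eta$, the set
$\sigma\cup f(\sigma)$ is a simplex of $Z$. Its matrix is congruent to
$Q(\sigma)\oplus\eta I$. So it lies in $Y$, or in $Y'$, whenever
$\sigma$ does. The prism operator therefore gives a chain homotopy
between $f$ and the inclusion of $K$ which respects both $Y$ and $Y'$.
Moreover,
\begin{equation}\label{eq:perturb}
Q(f(\sigma))=Q(\sigma)+\eta I.
\end{equation}
If $K\subseteq Y'$, then $f(K)\subseteq Y$ by \eqref{eq:perturb}. This
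shows that $H_*(Y',Y)=0$.

Now let $z$ be a relative $d$-cycle of $(Z,Y')$, and choose $\eta$ for
its support. Barycentric subdivision and its standard chain homotopy
preserve $C(Y')$, because $v\mapsto\hat v$ is affine. They do not
enlarge the union of the convex hulls. After repeated subdivision we
may thus assume, with the same $\eta$, that for each simplex $\sigma$
in the support all entries of $Q(\sigma)$ lie within less than
$\eta/(d+1)$ of one positive number $r$, namely one of the diagonal
entries. Then $Q(\sigma)-rJ$ has operator norm less than $\eta$. By
\eqref{eq:perturb} the chain $f(z)$ lies in $C(Y)$. Hence
$H_*(Z,Y')=0$.
\end{proof}

For a subspace $W\subseteq V$ let $G_W$ be its pointwise stabiliser.

\begin{lemma}\label{lem:stab}
Let $W\subseteq W'$ be finite-dimensional non-degenerate subspaces of
$V$ such that $N:=W'\cap W^\perp$ is negative definite. Then
$H_*(G_{W'};M)\to H_*(G_W;M)$ is an isomorphism.
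\end{lemma}

\begin{proof}
The groups $G_{W'}$ and $G_W$ are the directed unions of the groups
$G(U)$ and $G(U\oplus N)$, where $U$ runs over the finite-dimensional
non-degenerate subspaces of $W'^\perp$. Given $U$, choose a subspace
$N'\subseteq(W'\oplus U)^\perp$ isometric to $N$, and let
$g\in G(N\oplus N')$ exchange $N$ and $N'$. Then $g$ lies in $G_W$,
satisfies $w(g)=1$, centralises $G(U)$ and conjugates $G(U\oplus N)$
into $G_{W'}$. So every class coming from $G(U\oplus N)$ comes from
$G_{W'}$. Likewise, every class of $G(U)$ which dies in $G(U\oplus N)$
dies in $G_{W'}$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:infinite}}]
By Lemma \ref{lem:lorentz} we may replace $C(\Omega)$ by $C(Y)$. Let
$X$ be the semi-simplicial set of $G$-orbits on the tuples spanning
$C(Y)$. There is a spectral sequence
\[
E^1_{s,t}=\bigoplus_{[\sigma]\in X_s}H_t(G_{\langle\sigma\rangle};M)
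\ \Longrightarrow\ H_{s+t}(G;C(Y)\otimes M).
\]
All the spans $\langle\sigma\rangle$ have exactly one positive
direction. By Lemma \ref{lem:stab}, every face map therefore induces an
isomorphism between the corresponding summands. So the row $t$ is the
chain complex of $X$ with coefficients in a local system.

The orbit of a tuple $\sigma$ is determined by $Q(\sigma)$; repeated
entries of $\sigma$ correspond to repeated rows. By our description of
the matrices which occur, the rule $\gamma(Q):=(1/2)\oplus Q$ defines
maps $X_s\to X_{s+1}$. They satisfy $d_0\gamma=\mathrm{id}$ and
$d_{i+1}\gamma=\gamma d_i$, where on $X_0$ the last composite is to be
read as the constant vertex $(1/2)=Q(u)$. So the identity of the
realisation of $X$ extends over its cone, and $X$ is contractible.
Hence $E^2_{s,t}=0$ for $s>0$, and the vertex $u$ induces an
isomorphism $H_t(G_{p-1,\infty};M)\to E^2_{0,t}$. This proves the first
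assertion.

It follows that the left hand side of \eqref{eq:thom} is the
hyperhomology of the cone of the augmentation
$C(\Omega)\otimes M\to M$. The homology of this cone is $M^w$, in
degree $\kappa p$.
\end{proof}

\section{Comparison with the topological groups}\label{sec:top}

In this section we prove Theorem \ref{thmC}. Let $\D$ be $\R$ or $\C$,
and let $\ell$ be a prime. For a group $G$ as above put
\[
E_d(G;M):=H_d(BG^{\tp},BG;M),
\]
taking direct limits if an index is infinite. We use the following
known results.
\begin{enumerate}
\item[(K)] $E_*(G_{\infty,\infty};\F_\ell)=0$. This is Karoubi's theorem
\cite{Kar}, which builds on \cite{Sus}; see also \cite[Section 4]{Mir}.
\item[(M)] If $G^{\tp}$ has finitely many components, then
$H_*(G;\F_\ell)\to H_*(BG^{\tp};\F_\ell)$ is surjective. For any Lie
group, the homotopy fibre of $BG\to BG^{\tp}$ depends only on the Lie
algebra. Both facts are in \cite{Mil}.
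\end{enumerate}

\begin{proposition}\label{prop:half}
For all $p\ge0$ and all finite $A$ we have $E_*(G_{p,\infty};A)=0$.
\end{proposition}

\begin{proof}
We prove that $E_*(G_{p,\infty};M)=0$ for $M\in\{\F_\ell,\F_\ell^w\}$;
the assertion follows by passing to extensions. First let $p=\infty$.
By (K) it remains to treat $\D=\R$, $\ell$ odd and $M=\F_\ell^w$. Each
finite stage is centralised, at the next stage, by a reflection with
$w=-1$. So both the discrete and the topological homology vanish in the
limit.

For finite $p\ge1$ and $m$ consider the bundle with fibre $\Omega_m$
over the pair $(BG_{p,m}^{\tp},BG_{p,m})$. It is a spherical fibration
with orientation character $w$. As $\Omega_m$ retracts equivariantly
onto the orbit of $u$, the total space over $BG_{p,m}^{\tp}$ is
equivalent to $BG_{p-1,m}^{\tp}$. In the limit over $m$, Theorem
\ref{thm:infinite} identifies the homology of the total space over
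$BG_{p,m}$ with that of $G_{p-1,\infty}$. Both identifications are
induced by $u$ and are therefore compatible. So the relative Gysin
sequence reads
\begin{equation}\label{eq:gysin}
E_{d+1-\kappa p}(G_{p,\infty};M^w)\longrightarrow
E_d(G_{p-1,\infty};M)\longrightarrow E_d(G_{p,\infty};M).
\end{equation}
We show by induction on $d$ that $E_d(G_{p,\infty};M)=0$ for all
$p\ge1$ and both $M$. For $p\ge2$ the left hand term of
\eqref{eq:gysin} has degree less than $d$ and vanishes. So for $p\ge1$
the group $E_d(G_{p,\infty};M)$ injects into
$E_d(G_{\infty,\infty};M)=0$. Finally, \eqref{eq:gysin} with $p=1$
settles the case $p=0$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thmC} (i)}]
Put $n:=p+q$; all homology has coefficients in $A$. By Theorem
\ref{thm:finite}, for each $p'>p$ the map of pairs
$(G_{p',q},G_{p'-1,q})\to(G_{p',\infty},G_{p'-1,\infty})$ has a cone
without homology in degrees up to $n+1$. The exact sequences of triples
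and a direct limit show that
\begin{equation}\label{eq:excision}
H_d(G_{\infty,q},G_{p,q})\longrightarrow
H_d(G_{\infty,\infty},G_{p,\infty})
\quad\text{is bijective for }d\le n.
\end{equation}
The same is true for the topological classifying spaces. Indeed,
$BG_{p,q}^{\tp}\simeq B_p\times B_q$, where $B_p:=BG_{p,0}^{\tp}$. So
the cone has the homology of $(B_\infty,B_p)\times(B_\infty,B_q)$,
which vanishes in degrees below $\kappa(p+1)+\kappa(q+1)$.

By Proposition \ref{prop:half} and (K), the comparison map from the
discrete to the topological side is an isomorphism on the right hand
side of \eqref{eq:excision}. Hence it is one on the left hand side for
$d\le n$. By symmetry, Proposition \ref{prop:half} also applies to
$G_{\infty,q}$. The five lemma now gives an isomorphism on
$H_d(G_{p,q})$ for $d<n$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thmC} (ii)} and
\textup{(iii)}]
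Let $\Phi$ be the homotopy fibre of $BG_{p,q}\to BG_{p,q}^{\tp}$, and
suppose that $\D=\C$ or $\ell=2$. By (i) and (M) we have
$E_d(G_{p,q};\F_\ell)=0$ for $d\le p+q$. Suppose that
$\widetilde H_j(\Phi;\F_\ell)\ne0$, with $j$ minimal. By the Serre
spectral sequence, $E_{j+1}(G_{p,q};\F_\ell)$ is the group of
coinvariants of this module under $\pi_0(G_{p,q}^{\tp})$. The latter is
a finite $\ell$-group, so the coinvariants are non-zero. Hence
$j\ge p+q$.

By (M), the homotopy fibre for the given group $G$ is $\Phi$ in case
(iii). In case (ii) it is a direct factor of $\Phi$, because
$\mathfrak{su}(p,q)$ is a direct factor of $\mathfrak{u}(p,q)$. The
Serre spectral sequence gives $E_d(G;\F_\ell)=0$ for $d\le p+q$, and
passing to extensions we may replace $\F_\ell$ by $A$.
\end{proof}

\appendix
\section{Explicit examples}

\subsection{The first integral obstruction}
Suppose that $\kappa p<p+q$. Theorem \ref{thmB} gives
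\[
H_{\kappa p}(G_{p,q},G_{p-1,q};\Z)\cong
\begin{cases}\Z/2&\text{if }\D=\R,\\ \Z&\text{otherwise.}\end{cases}
\]
So the bound $cp$ in Theorem \ref{thmA} is attained in the unitary and
quaternionic cases. For $\Or(n,n)$ we obtain a non-zero obstruction in
degree $n$, which shows that $2$ has to be inverted.

\subsection{Optimality of the slope}
Let $n=2k-1$ and let $\ell$ be an odd prime. The $k$th Pontryagin class
of the first factor is a non-zero element of
\[
H^{2n+2}(B\Or(n+1)^{\tp}\times B\Or(n+1)^{\tp};\F_\ell),
\]
and it restricts to zero on $B\Or(n)^{\tp}\times B\Or(n)^{\tp}$. By (M)
it remains non-zero on the discrete group $\Or(n+1,n+1)$. Hence
$H_{2n+2}(\Or(n+1,n+1),\Or(n,n);\F_\ell)\ne0$. By universal
coefficients, the relative homology with coefficients in $\Z[1/2]$ is
non-zero in degree $2n+1$ or $2n+2$, whereas by Theorem \ref{thmA} it
vanishes in all degrees up to $2n$.

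\end{document}
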